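\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\Airy}{\mathrm{Airy}_\beta}

\title{Real moments of characteristic polynomials of $\beta$-ensembles,\\ from the bulk to the edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the large $N$ form of the joint moments of $|\det(\la-X)|$ for one-cut $\beta$-ensembles, for every $\beta>0$ and all real exponents greater than $-1$. The points may lie in the bulk, at the edges, or on any intermediate scale. They may approach each other at any speed, under an integrability condition when they merge. In the bulk we obtain a Fisher--Hartwig formula with an explicit constant.

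At the edge the constant is replaced by a universal function built from the $\Airy$ process. It continues the Hankel determinants of Br\'ezin and Hikami to non-integer order and to all $\beta$, and we compute its cross-over to the bulk.
\end{abstract}

\section{Introduction}

On the scale of their spacing, the eigenvalues of a large Hermitian random matrix are described by the sine-kernel inside the spectrum and by the Airy kernel at its ends. For the $\beta$-ensembles
\begin{equation}\label{P}
P(x_1,\dots,x_N)\propto\prod_{i<k}|x_i-x_k|^\beta\exp\Big(-\frac{\beta N}2\sum_iV(x_i)\Big),
\end{equation}
these kernels give way to the point processes $\Sine$ \cite{VV} and $\Airy$ \cite{RRV}. For any $\beta>0$ we write $\det(\la-X)=\prod_i(\la-x_i)$.

The moments of this polynomial involve all the eigenvalues, and yet they are universal as well. For $\beta=2$ and integer $K$, Br\'ezin and Hikami \cite{BH1} found in the bulk
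\begin{equation}\label{BH}
\av{D(\la)^{2K}}\sim(2\pi N\rho(\la))^{K^2}\prod_{l=0}^{K-1}\frac{l!}{(K+l)!}.
\end{equation}
Here $\rho$ is the density of states, and $D$, defined in (\ref{D}), is $|\det|$ divided by its exponential growth. In \cite{BH2} they showed that at the edge of the Gaussian spectrum the constant becomes a Hankel determinant of Airy derivatives. They left open its continuation to non-integer $K$.

Much has been learned since. For $\beta=2$, real exponents were treated in the bulk by Krasovsky \cite{Kr} and Charlier \cite{Ch}, and at the edge through Painlev\'e equations \cite{FW,IKO,WXZ}. Bulk results for the Gaussian ensembles with $\beta=1,4$ are in \cite{Ki}. For general $\beta$ and the classical weights, Desrosiers and Liu \cite{DL} obtained the bulk and edge limits for integer exponents by duality. Shen and Forrester \cite{SF} refined the bulk formula and suggested that it holds for non-integer exponents. On the circle, which has no edge, the conjecture of Forrester and Frankel \cite{FF} for real exponents was recently proved for all $\beta$ by Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN}. Limits in law for $\det(\la-X)$ are also known \cite{BMP,LP}, but they do not determine the moments.

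Here we treat real exponents on the line, for all $\beta$, for general potentials, and up to and including the edges. We assume that $V$ is real analytic, with $V'(x)\sim cx|x|^{d-2}$ at infinity for some $c>0$, $d\ge2$. We also assume that it is one-cut regular, with support normalized to $[-2,2]$. This means that the equilibrium measure is
\[
d\mu=\rho(x)\,dx,\qquad \rho(x)=\frac{r(x)}{2\pi}\sqrt{4-x^2},\qquad r>0\text{ on }[-2,2],
\]
and that $V(x)-2\int\log|x-x'|\,d\mu(x')$ equals a constant $c_V$ on $[-2,2]$ and exceeds it elsewhere. Put
\begin{equation}\label{D}
D(\la)=|\det(\la-X)|\,e^{-N(V(\la)-c_V)/2},\qquad M(f)=\sum_if(x_i)-N\int f\,d\mu .
\end{equation}
With $f(2\cos\theta)=\sum_{k\ge0}\hat f_k\cos k\theta$, define
\[
\sigma(f,g)=\frac1{2\beta}\sum_{k\ge1}k\hat f_k\hat g_k,\qquad
\cG(f)=\tfrac12\sigma(f,f)+\Big(\frac\beta2-1\Big)\sigma(f,\log\rho),\qquad
r_0=\exp\widehat{(\log r)}_0 .
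\]

The points are grouped into finitely many \emph{windows} $a$, with centres $E_a=E_a(N)$ and widths $\ell_a$, of two kinds.
\begin{itemize}
\item Bulk: $N^{2/3}(2-|E_a|)\to+\infty$ and $\ell_a=1/(2\pi N\rho(E_a))$.
\item Edge: $E_a=\pm2$ and $\ell_a=(Nr(E_a))^{-2/3}$.
\end{itemize}
Distinct windows satisfy $|E_a-E_{a'}|/(\ell_a+\ell_{a'})\to\infty$. The window $a$ contains finitely many points $\la_j=E_a+\ell_ay_j(N)$, where $y_j(N)\to y_j\in\mathbb R$. At the left edge the coordinate $y$ is reversed. Every sequence of tuples in $[-2-CN^{-2/3},2+CN^{-2/3}]$ has a subsequence of this form. The point $\la_j$ carries a real exponent $\gamma_j$, and $q_a=\sum_{j\in a}\gamma_j$.

For the points of one window, with total exponent $q$, and a point process $\Pi$, let
\[
\Phi_L=\prod_{p\in\Pi}\prod_j\Big(1+\frac{L^2}{(p-y_j)^2}\Big)^{-\gamma_j/2}.
\]
We normalize $\Sine$ to have intensity $1/2\pi$, and $\Airy$ as the limit of $N^{2/3}(x_i-2)$ for $V=x^2/2$. The two universal functions are
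\begin{align}
S_\beta(y;\gamma)&=\lim_{L\to\infty}\Big(\frac2L\Big)^{q^2/2\beta}e^{qL/2}\,\av{\Phi_L}_{\Sine},\label{S}\\
A_\beta(y;\gamma)&=\lim_{L\to\infty}\Big(\frac{2^{3/2}}L\Big)^{q^2/2\beta}(2\sqrt L)^{q(\frac1\beta-\frac12)}e^{-\frac23\sum_j\gamma_j\Re(y_j+iL)^{3/2}}\av{\Phi_L}_{\Airy}.\label{A}
\end{align}

\begin{theorem}
Let $\beta>0$, and let $h$ be real, Lipschitz on $\mathbb R$ and analytic near $[-2,2]$. Suppose that in each window the negative exponents attached to any one value of $y_j$ have sum greater than $-1$. Then the limits (\ref{S}), (\ref{A}) exist in $(0,\infty)$, and
\begin{multline}\label{main}
\Big\langle e^{M(h)}\prod_jD(\la_j)^{\gamma_j}\Big\rangle\sim e^{\cG(h)}\prod_{a<a'}|E_a-E_{a'}|^{-q_aq_{a'}/\beta}\\
\times\prod_a\ell_a^{-q_a^2/2\beta}\,(N\ell_ar_0)^{q_a(\frac12-\frac1\beta)}\,e^{-q_a(h(E_a)-\hat h_0)/\beta}\,F_a ,
\end{multline}
where $F_a=S_\beta(y;\gamma)$ for a bulk window and $F_a=A_\beta(y;\gamma)$ for an edge window. For a single point,
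\begin{equation}\label{C}
S_\beta(y;\gamma)=C_\beta(\gamma):=\lim_{n\to\infty}n^{-\gamma^2/2\beta}\prod_{k=0}^{n-1}\frac{\Gamma(1+\beta k/2)\,\Gamma(1+\gamma+\beta k/2)}{\Gamma(1+\gamma/2+\beta k/2)^2}.
\end{equation}
\end{theorem}

When the $y_j$ of each window are distinct, the hypothesis is $\gamma_j>-1$, which is necessary for the average to be finite. We do not obtain a rate of convergence. Nor do we treat jump singularities, points outside the spectrum at distance $\gg N^{-2/3}$, or the hard edge and external source considered in \cite{BH2}.

Section 2 proves (\ref{C}), and Section 3 draws the consequences at the edge. Sections 4--6 prove the rest of the Theorem. The use of loop equations for tilted measures goes back to Johansson \cite{Jo}, and our local law adapts that of Bourgade, Mody and Pain \cite{BMP}. The separation of a Gaussian factor from a local one follows the strategy of \cite{BF,BDHK}, where the local factor is handled by determinantal methods. In place of these we let the singularities move with the gas, and we identify the local factor by ergodicity.

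\section{Sine-kernel}

For distinct bulk windows with one point each and $h=0$, the Theorem reads
\begin{equation}\label{bulk}
\Big\langle\prod_jD(\la_j)^{\gamma_j}\Big\rangle\sim\prod_jC_\beta(\gamma_j)\,(2\pi N\rho(\la_j))^{\gamma_j^2/2\beta}\Big(\frac{2\pi\rho(\la_j)}{r_0}\Big)^{\gamma_j(\frac1\beta-\frac12)}\prod_{j<k}|\la_j-\la_k|^{-\gamma_j\gamma_k/\beta}.
\end{equation}
For $\beta=2$ and $\gamma=2K$ this is (\ref{BH}). For $V=x^2/2$ and one point, it is the formula expected in \cite{SF}, for real exponents. We now compute the constant by working on the circle.

We first record two identities used throughout. For a log-gas with density $e^{-H}$ and a smooth complex function $\xi$, compactly supported if the gas lives on the line, put $A_\xi=\sum_i(\xi'(x_i)-\xi(x_i)\partial_iH)$. Then for symmetric $\Psi$,
\begin{align}
\av{\Psi A_\xi}&=-\Big\langle\sum_i\xi(x_i)\partial_i\Psi\Big\rangle,\label{ibp}\\
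\av{|A_\xi|^2}&=\Big\langle\sum_i|\xi'(x_i)|^2+\sum_{i,k}\xi(x_i)\overline{\xi(x_k)}\,\partial_i\partial_kH\Big\rangle.\label{hess}
\end{align}
The first is an integration by parts. Collisions give no boundary term, because coinciding particles have the same velocity. The second follows on taking $\Psi=\overline{A_\xi}$ and using $\av{A_{\xi\bar\xi'}}=0$.

Let $x_i=e^{i\theta_i}$ be the circular $\beta$-ensemble. For $\gamma>-1$ and $0\le t<1$ put
\[
Z(t)=\Big\langle\prod_ie^{f(\theta_i)}\Big\rangle,\qquad f=\gamma\log\frac{|x-1|}{|x-t|},\qquad x=e^{i\theta}.
\]
By Morris's integral, $Z(0)$ is the product in (\ref{C}) with $n=N$ (see \cite{CMNN}). We now average with the weight $\prod e^f$. With $W(z)=\sum_i(x_i-z)^{-1}$ we have $(\log Z)'=\gamma\Re\av{W(t)}$.

Put $d=1-t$, and for $|z-t|\le d/2$ take $\xi=(x-z)^{-1}-(1-z)^{-1}$. It vanishes at $x=1$, so (\ref{ibp}) and (\ref{hess}) remain valid. One finds
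\begin{equation}\label{circ}
A_\xi=-\frac{i\beta}2W(N+zW)-i\Big(1-\frac\beta2\Big)(zW)'+\sum_i(\xi f')(\theta_i).
\end{equation}
From $f=-\frac\gamma2\log(t+d^2|x-1|^{-2})$ we get $|\xi f'|\lesssim|x-z|^{-2}$ and $|\xi|^2|f''|\lesssim|x-z|^{-4}$. Hence the $L^2$ norms of $A_\xi$ and of the last two terms of (\ref{circ}) are bounded by a multiple of the norm of
\[
\sum_i|x_i-z|^{-2}=\frac{N+2\Re(zW)}{1-|z|^2}.
\]
This quantity is positive, so $|N+zW|\ge N/2$. Therefore $N\|W\|_2\lesssim(N+\|W\|_2)/d$. When $Nd$ is large this gives $\|W(z)\|_2\lesssim1/d$, and then $\|W'(t)\|_2\lesssim1/d^2$ by Cauchy's formula.

At $z=t$,
\[
\xi f'=\frac{i\gamma}2\Big[-\frac t{(x-t)^2}+\Big(\frac{t^2}{1-t^2}-\frac1d\Big)\frac1{x-t}-\frac1{(1-t^2)(1-tx)}\Big],
\]
and $\sum_i(1-tx_i)^{-1}=N+t\overline{W(t)}$. Thus $\av{A_\xi}=0$ gives
\[
\av{W(t)}=-\frac{\gamma}{\beta(1-t^2)}+O\Big(\frac1{Nd^2}\Big).
\]
Integrating up to $t=e^{-L/N}$, we obtain for large fixed $L$
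\begin{equation}\label{circ2}
Z(e^{-L/N})=C_\beta(\gamma)\,(L/2)^{\gamma^2/2\beta}\,e^{O(1/L)+o(1)}.
\end{equation}

On the other hand, at this value of $t$,
\[
\prod_ie^{f(\theta_i)}=e^{\gamma L/2}\prod_i\Big(1+\frac{\sinh^2(L/2N)}{\sin^2(\theta_i/2)}\Big)^{-\gamma/2}.
\]
Under the unweighted ensemble, $\{N\theta_i\}$ has constant intensity and converges to $\Sine$ \cite{KS,Na}. So this product converges in law to $e^{\gamma L/2}\Phi_L$. It is uniformly integrable, by (\ref{circ2}) for an exponent $(1+\delta)\gamma>-1$. Letting $N\to\infty$ and then $L\to\infty$ proves (\ref{C}).

\section{Airy kernel}

At the edge the Theorem gives, for every real $K>-1/2$ and with $\ell=(Nr(2))^{-2/3}$,
\begin{equation}\label{edge}
\av{D(2+\ell y)^{2K}}\sim\ell^{-2K^2/\beta}\,(N\ell r_0)^{K(1-2/\beta)}\,A_\beta(y;2K).
\end{equation}
The potential enters only through the two numbers $r(2)$ and $r_0$.

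For $\beta=2$ and a positive integer $K$, comparison with the Gaussian result of \cite{BH2,FW} gives, in our normalization,
\[
A_2(y;2K)=\frac{(-2\pi)^K}{\prod_{l=0}^{2K-1}l!}\det\big[\mathrm{Ai}^{(j+k)}(y)\big]_{j,k=0}^{2K-1}.
\]
Thus (\ref{A}) continues these determinants in both $K$ and $\beta$, and the continuation is still the limit of the moments.

We have no closed form for $A_\beta$ in general, but its cross-over to the bulk is explicit:
\begin{equation}\label{cross}
A_\beta(y;\gamma)\sim C_\beta(\gamma)\,\big(2\sqrt{|y|}\big)^{\frac{\gamma^2}{2\beta}+\gamma(\frac1\beta-\frac12)},\qquad y\to-\infty .
\end{equation}
To see this, take $V=x^2/2$ and any sequence $y_k\to-\infty$. Choose $N_k$ so large that (\ref{edge}) holds at $y_k$ with relative error $1/k$, and $y_kN_k^{-2/3}\to0$. Along $N_k$, the point $2+y_kN_k^{-2/3}$ is a bulk window, of width $\sim N_k^{-2/3}/(2\sqrt{|y_k|})$. Comparing (\ref{bulk}) with (\ref{edge}) gives (\ref{cross}).

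As a check, $A_2(y;2)=2\pi(\mathrm{Ai}'(y)^2-y\,\mathrm{Ai}(y)^2)\sim2\sqrt{|y|}$, and $C_2(2)=1$.

\section{Finite $N$ results}

We use the notation
\[
s(z)=\frac1N\sum_i\frac1{z-x_i},\qquad m(z)=\int\frac{d\mu(x)}{z-x},\qquad Y=N(s-m),\qquad g_w(x)=\log|w-x|.
\]
With $b(z)=\sqrt{z^2-4}\sim z$, one has $V'-2m=rb$. Write $z=\zeta+1/\zeta$ and $w=\omega+1/\omega$ with $|\zeta|,|\omega|<1$. Then $\widehat{(g_w)}_k=-2\Re\omega^k/k$ for $k\ge1$, so
\begin{equation}\label{cov}
\sigma(g_z,g_w)=-\frac1\beta\log\big(|1-\zeta\omega||1-\zeta\bar\omega|\big),\qquad
\sigma(g_w,f)=-\frac1\beta\Re\sum_{k\ge1}\hat f_k\omega^k .
\end{equation}
For $f=\log\sqrt{4-x^2}$ the last sum is $\log(1-\omega^2)$.

Fix an ellipse $\Gamma$ around $[-2,2]$, so thin that $V,h,r,1/r$ are holomorphic on and inside it. Fix an interval $I=[-2-\delta,2+\delta]$ inside $\Gamma$. For a small $\tau_0$ and any constant $R$, let
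\[
\cD=\{z=E+i\eta:\ 0<\eta\le2\tau_0,\quad|E|\le2+\eta+RN^{-2/3},\quad N\eta|b(z)|\ge1/R\}.
\]
We take $\tau_0$ so small that $\cD$ stays at a positive distance inside $\Gamma$. Decreasing it if necessary, independently of $R$, we have on $\cD$ for large $N$
\begin{equation}\label{geom}
\eta\lesssim|b|^2,\qquad|\Im m|\lesssim|b|,\qquad\Im(m+rb)\gtrsim|b| .
\end{equation}
Indeed $\arg b$ stays away from $0$ and $\pi$, while $\Im V'$ and $\Im r$ are $O(\eta)$.

Call $f$ \emph{admissible} if $f=h+\sum_kc_kg_{w_k}$ with at most $R$ \emph{charges}, $|c_k|\le R$ and $w_k\in\cD$. Let $Z(f)=\av{e^{M(f)}}$, and let $\av\cdot_f$ be the average for the measure $P_f=e^{M(f)}P/Z(f)$. Throughout, $N$ is large. Constants depend on $\beta,V,R$ and on bounds for $h$, but not otherwise on $f$.

\subsection*{A priori bounds}

Let $W_1$ be the Wasserstein distance between the empirical measure and $\mu$. We use two known estimates:
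\[
P(W_1\ge t)\le e^{-cN^2t^2}\quad(t\ge N^{-1/4}),\qquad P(\text{some }x_i\notin I)\le e^{-cN}.
\]
They are proved in \cite{MM} and \cite{BG} respectively.

Raise a charge $w$ of height less than $N^{-1/8}$ to that height. The new function $g_w$ is $N^{1/8}$-Lipschitz. It differs from the old one by at most $C\log N/(1+N^{1/4}(x-\Re w)^2)$. Hence $|M(f)|\lesssim(N^{7/8}+N^{9/8}W_1)\log N$, and $dP_f/dP$ has $L^2$ norm $e^{o(N)}$. So the event
\[
\Omega=\{\text{all }x_i\in I,\ W_1\le N^{-1/4}\}
\]
has $P_f$-probability at least $1-e^{-cN}$. On $\Omega$ we have $|Y|+|Y'|\lesssim N^{3/4}$ on $\Gamma$.

In the next two lemmas, averages and the norm $\|\cdot\|$ of $L^2(P_f)$ are restricted to $\Omega$. This changes the averages of polynomially bounded quantities by $O(e^{-cN})$.

\subsection*{Loop equation}

Let $A_z$ be $A_\xi$ for the measure $P_f$ and $\xi=\chi(x)/(z-x)$. Here $\chi$ is a smooth cut-off, equal to $1$ on $I$ and supported inside $\Gamma$. Using the equation $m^2-V'm+\int\frac{V'(z)-V'(x)}{z-x}d\mu(x)=0$, we get on $\Omega$
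\begin{equation}\label{loop}
\frac2\beta A_z=Y^2-NrbY+N\Delta+B,
\end{equation}
where
\[
\Delta(z)=M\Big(\frac{V'(z)-V'(\cdot)}{z-\cdot}\Big),\qquad
B(z)=\Big(1-\frac2\beta\Big)Ns'(z)+\frac2\beta\sum_i\frac{f'(x_i)}{z-x_i}.
\]
The function $\Delta$ is holomorphic inside $\Gamma$.

\begin{lemma}\label{L1}
For admissible $f$, one has $\oint_\Gamma\|Y\|^2|dz|\lesssim1$, and $\|Y(z)\|\lesssim1/\eta$ on $\cD$.
\end{lemma}

\begin{proof}
Let $u=|Y|/(N|b|)$ and $\Theta=1+\max_k\|u(w_k)\|$. By (\ref{geom}),
\begin{equation}\label{ward}
\sum_i|z-x_i|^{-2}=\frac{N|\Im s|}{\eta}\lesssim\frac{N|b|}\eta(1+u)\lesssim N^2|b|^2(1+u),\qquad z\in\cD .
\end{equation}

On $\Gamma$, (\ref{hess}), (\ref{ward}) and $|g_w''|\le|w-x|^{-2}$ give $\|A_z\|+\|B\|\lesssim N\Theta$. Divide (\ref{loop}) by $Nr$. Apply the Cauchy projection onto functions holomorphic outside $\Gamma$ and zero at infinity, which is bounded on $L^2(\Gamma)$. It fixes $bY$ and annihilates $\Delta/r$. Since $|Y|^2/N\lesssim N^{-1/4}|Y|$, the quadratic term can be absorbed, and $\oint\|Y\|^2|dz|\lesssim\Theta^2$. By Cauchy's formula $\|\Delta\|\lesssim\Theta$ on $\cD$.

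Now let $z\in\cD$, and let $w$ be a charge or its conjugate. We claim that
\begin{equation}\label{two}
\Big|\sum_i\frac1{(x_i-w)(z-x_i)}\Big|+\Big(\sum_i\frac1{|x_i-w|^2|z-x_i|^2}\Big)^{1/2}\lesssim\frac{N|b(z)|}\eta\big(1+u(z)+u(w)\big).
\end{equation}
If $|z-w|<\eta/2$, then $|x_i-w|\ge|z-x_i|/2$ and (\ref{ward}) suffices. Otherwise the first sum equals $N(s(z)-s(w))/(z-w)$. The second sum is at most $2|z-w|^{-2}\sum_i(|z-x_i|^{-2}+|w-x_i|^{-2})$. We then use (\ref{ward}) together with
\[
|m(z)-m(w)|\lesssim|z-w|+|b(z)|+|b(w)|,\qquad
\frac{|b(w)|}{|z-w|}\lesssim\frac{|b(z)|+|z-w|^{1/2}}{|z-w|}\lesssim\frac{|b(z)|}\eta .
\]
This proves (\ref{two}).

The contribution of $h$ to $B$ is $\frac2\beta Nh'(z)s(z)+O(N)$. The two-body part of (\ref{hess}) is bounded by a multiple of $(\sum_i|z-x_i|^{-2})^2$. Hence
\[
\|A_z\|+\|B\|+N\|\Delta\|\lesssim\frac{N|b|}\eta(\Theta+\|u\|).
\]
Since $\Im s<0$, (\ref{geom}) gives $|Y-Nrb|=N|s-m-rb|\gtrsim N|b|(1+u)$. So (\ref{loop}) implies
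\[
\|u(z)\|+\|u(z)\|^2\lesssim\frac{\Theta+\|u(z)\|}{N\eta|b(z)|}.
\]
Taking for $z$ the maximizing charge gives $\Theta\lesssim1$. For general $z$ we then get first $\|u\|\lesssim1$, and next $\|u\|\lesssim1/(N\eta|b|)$.
\end{proof}

Put $G(z)=\av{Y(z)}_f$. Its Gaussian approximation is the derivative of $\cG$ at $f$ in the direction $1/(z-\cdot)$, namely
\[
G_0(z)=\frac1{\beta b(z)}\sum_{k\ge1}k\hat F_k\zeta^k,\qquad F=f+\Big(\frac\beta2-1\Big)\log\rho .
\]
Since $1-|\zeta|\gtrsim\eta/|b|$, we have $|G_0|\lesssim1/\eta$ on $\cD$.

\begin{lemma}\label{L2}
For admissible $f$ and $z\in\cD$,
\begin{equation}\label{mean}
b(z)(G-G_0)(z)=\frac{\cE(z)}{Nr(z)}-\frac1{2\pi i}\oint_\Gamma\frac{\cE(z')\,dz'}{Nr(z')(z'-z)},
\end{equation}
where, on $\cD\cup\Gamma$,
\[
\cE(z)=\Big\langle Y^2+\Big(1-\frac2\beta\Big)Y'+\frac2\beta M\Big(\frac{f'}{z-\cdot}\Big)\Big\rangle_f+O(e^{-cN}).
\]
Moreover $\log Z(h)=\cG(h)+o(1)$.
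\end{lemma}

\begin{proof}
Averaging (\ref{loop}) gives
\[
rbG=\av\Delta_f+\frac2\beta\int\frac{\rho(x) F'(x)}{z-x}\,dx+\frac\cE N .
\]
The middle term and $rbG_0$ have the same jump $-4\pi i\rho F'/\beta$ across $(-2,2)$. Both are $O(|z\mp2|^{-1/2})$ at its ends. Thus $b(G-G_0)-\cE/(Nr)$ is holomorphic inside $\Gamma$. Apply Cauchy's formula to it. The term $b(G-G_0)$ drops out of the integral, being holomorphic outside $\Gamma$ and zero at infinity. This is (\ref{mean}).

For $f=th$ we have $\cE=O(N^{3/4})$ in $L^2(\Gamma)$. The Cauchy projection then gives $G-G_0=O(N^{-1/4})$ in $L^2(\Gamma)$. Now integrate $\partial_t\log Z(th)=\frac1{2\pi i}\oint hG\,dz+o(1)$ over $0\le t\le1$. This recovers Johansson's theorem \cite{Jo}.
\end{proof}

\subsection*{Approaching the real axis}

From now on $\ell_j$ denotes the width of the window of $\la_j$.

\begin{lemma}\label{L3}
Let $f$ be admissible and $t$ real. If $w,w'$ are joined by a segment in $\cD$ along which $\int|dz|/\eta\le C$, then $\av{e^{tM(g_w-g_{w'})}}_f\lesssim_{t,C}1$. Also $\Lambda=1+\sum_j\ell_j|Y(\la_j+i\ell_j)|$ satisfies $\av{e^{t\Lambda}}_f\lesssim_t1$.
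\end{lemma}

\begin{proof}
The $t$-derivative of the logarithm of the first average is the mean of $M(g_w-g_{w'})$ under an admissible tilt, with a larger $R$. By Lemma \ref{L1} it is $O(\int|dz|/\eta)$.

Next let $w=\la_j+i\ell_j$ and $\Sigma=\sum_i\ell_j^2|w-x_i|^{-2}$. Since $N\ell_j|b(w)|\lesssim1$,
\[
M(g_{w+i\ell_j}-g_w)\ge c\Sigma-C,\qquad
M(g_{w+\ell_j}-g_w)=\ell_j\Re Y(w)+O(1+\Sigma),
\]
and $\ell_j|\Im Y(w)|\le\Sigma+C$. H\"older's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{L4}
Under the hypothesis of the Theorem, let $f_\eps=f^\flat+\sum_j\gamma_jg_{\la_j+i\eps\ell_j}$. Here $f^\flat=h$, or $f^\flat=-\sum_j\gamma_jg_{\la_j+iL\ell_j}$ with $L\ge1$. Then $\limsup_N|\log Z(f_\eps)-\log Z(f_0)|$ tends to $0$ with $\eps$, uniformly in $L$.
\end{lemma}

\begin{proof}
We average under $P_{f_1}$. The variables
\[
U_j(\eps)=\prod_i\frac{|\la_j+i\eps\ell_j-x_i|}{|\la_j+i\ell_j-x_i|}\le1
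\]
increase with $\eps\in[0,1]$. The deterministic centring in $M(f_\eps)$ changes by $O(\eps)$ between $0$ and $\eps$. So it suffices to study $\av{\prod_jU_j(\eps)^{\gamma_j}}$.

Let $\mathcal J$ be a set of indices, no two of which have both the same window and the same $y_j$, and let $c_j>-1$. We first show that
\begin{equation}\label{weg}
\Big\langle\prod_{\mathcal J}U_j(\eps)^{c_j}\Big\rangle=\Big\langle\prod_{\mathcal J}U_j(0)^{c_j}\Big\rangle+O(\eps^c),\qquad\text{with both averages bounded.}
\end{equation}
Choose $\delta_1>0$ so that the intervals $J_j=\{|x-\la_j|\le2\delta_1\ell_j\}$, $j\in\mathcal J$, are disjoint. Condition on the particles outside them and on the labels inside each. There are $O(\Lambda)$ particles inside, and moving one of them changes $\Lambda$ by $O(1)$. So, given the conditioning, $\Lambda$ is comparable to its infimum $\Lambda_*$. Let $z_\eps$ be the conditional average of $\prod_{\mathcal J}U_j(\eps)^{c_j}$. Let $\av\cdot_\eps$ denote the conditional average with this product as a weight.

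Fix $j$, write $y=(x-\la_j)/\ell_j$, and choose $\alpha\in(0,1)$ with $\alpha+c_j>0$. We apply (\ref{ibp}) with
\[
\xi=\ell_j\psi(y),\qquad\psi(y)=\chi_1(y)\,y\,(y^2+\eps^2)^{(\alpha-1)/2},
\]
where $\chi_1=1$ for $|y|\le\delta_1/2$ and $\chi_1=0$ for $|y|\ge\delta_1$. The functions $\psi'$ and $\psi'+c_j\psi y/(y^2+\eps^2)$ are bounded below. For $|y|\le\delta_1/2$ both are $\gtrsim(y^2+\eps^2)^{(\alpha-1)/2}$. Let $n_t$ count the particles with $|y|\le t$, where $\eps\le t\le\delta_1/2$. Then the terms of $A_\xi$ coming from $\xi'$, from the charge at $\la_j+i\eps\ell_j$ and from pairs inside $J_j$ add up to at least $ct^{\alpha-1}n_t^2-C\Lambda_*^2$.

The other terms are $O(\Lambda_*^2)$. Indeed the other charges and $h$ exert a force $O(1/\ell_j)$ on the support of $\xi$, and there
\[
\sum_{x_k\notin J_j}\frac1{x-x_k}-\frac N2V'(x)=Ns(\la_j+i\ell_j)-\frac N2V'(x)+O(\Lambda/\ell_j)=O(\Lambda/\ell_j).
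\]
Since $\av{A_\xi}_\eps=0$, we get $\av{n_t}_\eps\lesssim\Lambda_*t^{(1-\alpha)/2}$.

Now $\partial_\eps\log U_j=\sum_i\eps/((x_i-\la_j)^2\ell_j^{-2}+\eps^2)$. A dyadic summation gives $|\partial_\eps\log z_\eps|\lesssim\Lambda_*\eps^{c-1}$ for some $c>0$. As $z_1=1$, it follows that $z_\eps\le e^{C\Lambda_*}$ and $|z_\eps-z_0|\le\eps^ce^{C\Lambda_*}$. Lemma \ref{L3} gives (\ref{weg}).

Use (\ref{weg}) with a single index and $c_j=1$, then $c_j=-1/2$. It shows that $\log U_j(0)$ is tight and that $U_j(\eps)/U_j(0)\to1$ in probability, uniformly in $N$.

It remains to check uniform integrability. Factors with $\gamma_j\ge0$ are at most $1$. Consider a group of negative exponents with the same window and the same $y_j$, and with sum $\gamma_*>-1$. The product of its factors is at most $\max_jU_j(0)^{\gamma_*}$. So (\ref{weg}) bounds a moment of order greater than $1$ of $\prod_jU_j(\eps)^{\gamma_j}$.
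\end{proof}

\section{Local limits}

We need three known facts.

(i) For $V=x^2/2$, the points $(x_i-E)/\ell$ converge to $\Sine$ in every bulk window \cite[Theorem 1]{VV}.

(ii) In the tridiagonal model \cite{DE} of the same ensemble, the largest eigenvalues converge to $\Airy$. They do so jointly with the rescaled partial sums of the entries in the first $O(N^{1/3})$ rows. The limit is a function of $B_1+B_2$, where $B_1,B_2$ are the independent Brownian motions, of equal variance, that come from the diagonal and off-diagonal entries \cite[Sections 5, 6]{RRV}.

(iii) $\Sine$ is ergodic under translations \cite[Theorem 2.5]{Go}. It is even tail trivial \cite{AS}; see also \cite{DM}.

The next lemma extends known universality results \cite{Sh,BFG} to the joint form that we need.

\begin{lemma}\label{L5}
Let $h=h_N$ be uniformly Lipschitz, and holomorphic and uniformly bounded in a fixed neighbourhood of $[-2,2]$. Under $P_h$, the rescaled point processes $\Pi_a$ of the windows converge to independent $\Sine$ and $\Airy$ processes.
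\end{lemma}

\begin{proof}
Write $\kappa_a=4-E_a^2$. By Lemma \ref{L1} at $E_a+it\ell_a$, the number $n_t$ of points of $\Pi_a$ in $[-t,t]$, $t\ge1$, satisfies
\begin{equation}\label{count}
\|n_t\|_2\lesssim t^{3/2},\qquad\text{and in the bulk}\quad\|n_t\|_2\lesssim t\big(1+(t\ell_a/\kappa_a)^{1/2}\big).
\end{equation}
For $t\ell_a>\tau_0$ these bounds follow from $n_t\le N$. In particular the processes are tight, and we may work along a convergent subsequence.

\emph{Comparison with the Gaussian ensemble.} We use Shcherbina's change of variables \cite{Sh}. Let $T$ be the increasing map that sends the semicircle law $\mu_0$ to $\mu$. Both densities vanish as square roots, so $T$ is analytic near $[-2,2]$, with $T'>0$ and $T'(\pm2)=r(\pm2)^{-2/3}$. Put $k(x,x')=\log\frac{T(x)-T(x')}{x-x'}$. The function $V(T(x))-x^2/2-2\int k(x,\cdot)\,d\mu_0$ is constant on $[-2,2]$, hence also nearby.

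Consider the event that all particles are near $[-2,2]$, whose probability tends to $1$. On it, the law of $(T^{-1}(x_i))$ under $P_h$ has density $e^\Xi/c_N$ with respect to the Gaussian ensemble, where
\[
\Xi=\frac\beta2\iint k\,dM_0\,dM_0+M_0\Big(\Big(1-\frac\beta2\Big)\log T'+h\circ T\Big).
\]
Here $M_0$ is the signed measure $\sum_i\delta_{T^{-1}(x_i)}-N\mu_0$. By Cauchy's formula and Lemma \ref{L1} on a thin ellipse, $\Xi$ is tight under both laws. Hence $c_N$ is bounded above and below, and the densities are uniformly integrable.

The map $T$ sends Gaussian windows to windows of the same kind, with asymptotically the correct widths. By (i), the limit law of each bulk $\Pi_a$ is therefore absolutely continuous with respect to $\Sine$.

\emph{Edges.} Conjugating the tridiagonal matrix $H$ by $\mathrm{diag}((-1)^k)$ turns $-H$ into $H$ with its diagonal negated. So by (ii) the two Gaussian edges converge to functions of the independent processes $B_2+B_1$ and $B_2-B_1$.

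The trace $\mathrm{Tr}\,H^p$ is a sum of $O(N)$ terms of variance $O(1/N)$, each involving boundedly many consecutive rows. The terms that meet the first $N^{1/2}$ rows have total variance $O(N^{-1/2})$. Thus the centred traces are asymptotically independent of the two edges. So is $\Xi$, by polynomial approximation and Lemma \ref{L1}. The weight $e^\Xi/c_N$ therefore leaves the joint limit at the edges unchanged.

\emph{Bulk.} We use an argument of Mermin--Wagner type, as in \cite{FP}. Fix a bulk window $a$ and a large $Q$. Let $\psi$ be smooth and even, equal to $1$ on $[-\sqrt Q,\sqrt Q]$ and to $0$ off $[-Q,Q]$, with $|\psi'(y)|\lesssim1/((1+|y|)\log Q)$. Put $\xi(x)=\ell_a\psi((x-E_a)/\ell_a)$.

Take two points with $1+|y|$ in the dyadic blocks of indices $k\le k'$. The difference quotient of $\psi$ between them is $O((1+k'-k)2^{-k'}/\log Q)$, and it vanishes if $2^k>Q+1$. For $2^k\le Q+1$ and large $N$, (\ref{count}) bounds the product of the $L^2$ norms of the two block counts by $C2^{k+k'}2^{(k'-k)/2}$. So (\ref{hess}) gives
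\[
\av{A_\xi^2}_h\lesssim\frac1{\log^2Q}\sum_{2^k\le Q+1}\ \sum_{k'\ge k}(1+k'-k)^22^{-(k'-k)/2}+N\ell_a^2Q\lesssim\frac1{\log Q}+o(1).
\]

Let $\Psi_a(\Pi)=\exp(-\sum_{p\in\Pi}\varphi(p))$ with $0\le\varphi\in C_c^\infty$. Let $\Psi$ be a product of such functionals of the other windows. For large $Q$ and $N$, (\ref{ibp}) gives
\[
\Big|\Big\langle\Psi\,\frac{d}{dv}\Big|_{v=0}\Psi_a(\Pi_a+v)\Big\rangle_h\Big|\le\|A_\xi\|_2 .
\]
Let $N\to\infty$, using (\ref{count}), and then $Q\to\infty$. Since $\varphi$ is arbitrary, the limit law of $\Pi_a$ weighted by $\Psi$ is translation invariant. It is also absolutely continuous with respect to $\Sine$. By (iii) it is a multiple of $\Sine$. So $\Pi_a$ is $\Sine$ and is independent of all the other windows.
\end{proof}

\section{Matching of the scales}

We now prove (\ref{main}). Fix $\eps\in(0,1)$ and then a large $L$. Until the last step, constants may depend on $\eps$ but not on $L$, and $o(1)$ refers to $N\to\infty$. Put
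\[
k_a=\sum_{j\in a}\gamma_jg_{\la_j+i\eps\ell_a},\qquad k_a^L=\sum_{j\in a}\gamma_jg_{\la_j+iL\ell_a},\qquad f_\eps=h+\sum_ak_a .
\]

\subsection*{Screening the charges}

We bring an opposite charge down towards each point. For $\tau$ decreasing from $\tau_0$ to $0$, let
\[
z_j(\tau)=\la_j+i\max(\tau,L\ell_a),\qquad w_j(\tau)=\la_j+t_a(\tau)+i\eps\ell_a\qquad(j\in a),
\]
\[
f^\tau=\tilde h+\sum_j\gamma_j\big(g_{w_j(\tau)}-g_{z_j(\tau)}\big),\qquad\tilde h=h+\sum_j\gamma_jg_{\la_j+i\tau_0}.
\]
The real shifts $t_a$ start from $t_a(\tau_0)=0$, so that $f^{\tau_0}=f_\eps$. Define
\[
v_a(\tau)=\frac2{\beta Nr(E_a)}\sum_{j:\ \tau>L\ell_j}\gamma_j\Im\frac1{b(z_j)(z_j-E_a)} .
\]
We take $t_a'=v_a$ for bulk windows and $t_a=0$ for edge windows.

We first bound the shifts. Let $\kappa=|4-\la_j^2|$ and $d=|\la_j-E_a|$. The range $L\ell_j<\tau\le\kappa$ occurs only for bulk points. There $b(z_j)=i\sqrt\kappa\,(1+O(\tau/\kappa))$, so the imaginary part above is
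\[
O\Big(\kappa^{-1/2}\Big[\frac d{d^2+\tau^2}+\frac{\tau/\kappa}{d+\tau}\Big]\Big).
\]
For $\tau\ge\kappa$ it is $O(\tau^{-1/2}(d+\tau)^{-1})$. In all, the index $j$ contributes $O(N^{-1}(\kappa+d+L\ell_j)^{-1/2})$ to $\int|v_a|\,d\tau$. Since $\kappa+d\gtrsim\kappa_a$,
\begin{equation}\label{shift}
\int|v_a|\,d\tau\lesssim\ell_a\quad\text{(bulk)},\qquad\int|v_a|\,d\tau\lesssim\ell_a\big(L^{-1/2}+o(1)\big)\quad\text{(edge)}.
\end{equation}
In particular all the $f^\tau$ are admissible, with $R$ independent of $L$. Here the terms of $\tilde h-h$ are counted as charges.

Put $D_a=\sum_{j\in a}\gamma_j\Re G(w_j)$, and define $D_a^0$ in the same way from $G_0$. Up to exponentially small terms,
\begin{equation}\label{flow}
\frac d{d\tau}\big[\log Z(f^\tau)-\cG(f^\tau)\big]=\sum_{j:\ \tau>L\ell_j}\gamma_j\Im(G-G_0)(z_j)+\sum_at_a'(D_a-D_a^0).
\end{equation}

We apply Lemma \ref{L2} at a point $z=z_j$ of height $\tau$. A charge $c$ at $w$ contributes to $\cE(z)$ the amount
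\[
\frac c\beta\Big[\frac{G(z)-G(w)}{z-w}+\frac{G(z)-\overline{G(w)}}{z-\bar w}\Big].
\]
By Lemma \ref{L1} and Cauchy's estimate, this is $O(\tau^{-2})$ for the charges of height at least $\tau$, that is, for all except the $w_k$. The terms $Y^2$, $Y'$ and $h'$ are also $O(\tau^{-2})$. For $k\in a$ we have $|w_k-E_a|\lesssim\ell_a$, $|G(w_k)|\lesssim1/\ell_a$ and $|z-w_k|\ge|z-E_a|/2$. Hence
\[
\cE(z)=-\frac2\beta\sum_a\frac{D_a}{z-E_a}+O(\tau^{-2}).
\]
The same expression holds on $\Gamma$, with an error $O(N^{3/4}+1/\tau)$ in $L^1(\Gamma)$. So (\ref{mean}) gives
\[
(G-G_0)(z)=-\frac2{\beta N}\sum_a\frac{D_a}{r(E_a)\,b(z)(z-E_a)}+O\Big(\frac1{N\tau^2|b(z)|}+\frac{N^{-1/4}}{|b(z)|}\Big).
\]
The error integrates over $\tau>L\ell_j$ to $O(1/L)+o(1)$. The main term contributes $-\sum_av_aD_a$ to (\ref{flow}). In the bulk it is cancelled by the motion of the charges, which is the purpose of the shifts. What remains is
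\[
-\sum_{\text{bulk}}v_aD_a^0-\sum_{\text{edge}}v_aD_a .
\]
The edge terms integrate to $O(L^{-1/2})+o(1)$, by (\ref{shift}) and $|D_a|\lesssim1/\ell_a$.

In the bulk, $D_a^0$ is the derivative of $\cG$ under a common translation of the $w_j$, $j\in a$. Rewrite (\ref{cov}) as
\begin{equation}\label{cov2}
-\beta\sigma(g_z,g_w)=\log|z-\bar w|+\log\frac{|\zeta\omega||1-\zeta\omega|}{|\zeta-\bar\omega|}.
\end{equation}
Let $w$ lie in the window $a$. Then $|1-\zeta\omega|$, $|\zeta-\bar\omega|$ and $|b(w)|$ are all $\gtrsim\sqrt{\kappa_a}$. So the last logarithm has $w$-gradient $O(1/\kappa_a)=o(1/\ell_a)$. The same bound holds for $\sigma(g_w,h)$ and $\sigma(g_w,\log\rho)$. The first logarithm is invariant when both charges are translated. Otherwise its gradient is $O(1/(L\ell_a))$. Thus $|D_a^0|\lesssim1/(L\ell_a)$, and the bulk terms integrate to $O(1/L)$.

At $\tau=0$, finally, we translate each $z_j$ by $t_a(0)$. This changes $\log Z$ and $\cG$ by $O(1/L)$, since $|G|+|G_0|\lesssim1/(L\ell_a)$ along the way. Let $\varphi_a$ be $k_a-k_a^L$ translated by $t_a(0)$, and let $f^\sharp=\tilde h+\sum_a\varphi_a$. We have proved
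\begin{equation}\label{screen}
\log Z(f_\eps)=\log Z(f^\sharp)+\cG(f_\eps)-\cG(f^\sharp)+O(L^{-1/2})+o(1).
\end{equation}

\subsection*{The local factor}

Apply Lemma \ref{L5} to $\tilde h$, with a thinner ellipse, and to the windows centred at $E_a+t_a(0)$. In the window coordinate, $\varphi_a$ is smooth and $O(y^{-2})$. Its tails are controlled by (\ref{count}). The variable $\exp\sum_aM(\varphi_a)$ is uniformly integrable by Lemma \ref{L3}. With $\log Z(\tilde h)=\cG(\tilde h)+o(1)$, we obtain
\begin{equation}\label{local}
\log Z(f^\sharp)=\cG(\tilde h)+\sum_a\big(\log\av{\Phi_{\eps,L}}+e_a\big)+o(1).
\end{equation}
Here $\Phi_{\eps,L}=\prod_p\prod_{j\in a}\big|\frac{p-y_j-i\eps}{p-y_j-iL}\big|^{\gamma_j}$ is averaged over the limit process of the window. The constant $e_a=-\lim N\int\varphi_a\,d\mu$ is computed from the limiting densities $1/2\pi$ and $\sqrt{(-p)_+}/\pi$:
\[
e_a=\frac{q_a(L-\eps)}2\quad\text{(bulk)},\qquad
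e_a=\frac23\sum_{j\in a}\gamma_j\Re\big[(y_j+i\eps)^{3/2}-(y_j+iL)^{3/2}\big]\quad\text{(edge)}.
\]

\subsection*{The Gaussian factor}

Let $z,w$ lie in distinct windows $a,a'$, and put $d=|E_a-E_{a'}|$. At the centres, the two factors in (\ref{cov}) have product $d$, and each is $\gtrsim d/(\sqrt{\kappa_a}+\sqrt d)$. Within the window, $\zeta$ varies by $O(\ell_a/(\sqrt{\kappa_a}+\sqrt{\ell_a}))$, which is negligible in comparison. The same applies to $\omega$. Hence
\[
\sigma(g_z,g_w)=-\frac{\log d}\beta+o(1),\qquad\sigma(g_z,h)=-\frac{h(E_a)-\hat h_0}\beta+o(1).
\]
Each $\varphi_a$ has total charge zero, so $\cG(f^\sharp)=\cG(\tilde h)+\sum_a\cG(\varphi_a)+o(1)$. The cross terms in $\cG(f_\eps)$ give the factors of (\ref{main}) that contain $|E_a-E_{a'}|$ and $h(E_a)$.

Next let $z,w$ lie in the same window, with coordinates $u,u'$ in the upper half-plane. From (\ref{cov}) and (\ref{cov2}), up to $o(1)$,
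\[
\begin{array}{l|c|c}
&-\beta\sigma(g_z,g_w)&-\beta\sigma(g_z,\log\rho)\\\hline
\text{bulk}&\log(\ell_a|u-\overline{u'}|)&-\log(N\ell_ar_0)\\
\text{edge}&\log\big(\ell_a|\sqrt u+\sqrt{u'}|\,|\sqrt u+\overline{\sqrt{u'}}|\big)&-\log(N\ell_ar_0)+\log(2\sqrt{|u|})
\end{array}
\]
In particular the shift changes $\cG(\varphi_a)$ only by $o(1)$. Therefore
\[
\cG(k_a)-\cG(\varphi_a)=\sigma(k_a,k_a^L)-\tfrac12\sigma(k_a^L,k_a^L)+\Big(\frac\beta2-1\Big)\sigma(k_a^L,\log\rho)+o(1).
\]
Up to $O(L^{-1/2})+o(1)$, this equals
\[
\frac{q_a^2}{2\beta}\log\frac2{L\ell_a}+q_a\Big(\frac12-\frac1\beta\Big)\log(N\ell_ar_0)\qquad\text{(bulk)},
\]
\[
\frac{q_a^2}{2\beta}\log\frac{2^{3/2}}{L\ell_a}+q_a\Big(\frac12-\frac1\beta\Big)\log\frac{N\ell_ar_0}{2\sqrt L}\qquad\text{(edge)}.
\]

\subsection*{Removing the regularization}

Lemma \ref{L4} replaces $Z(f_\eps)$ by $Z(f_0)$, with a relative error that vanishes with $\eps$.

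Its second case, followed by $N\to\infty$, shows that $\av{\Phi_{\eps,L}}/\av{\Phi_{\eps',L}}\to1$ as $\eps,\eps'\to0$, uniformly in $L$. With a single exponent $-1/2$, this and Fatou's lemma show that the limit process almost surely has no point at $y_j$. So $\Phi_{\eps',L}\to\Phi_L$ almost surely as $\eps'\to0$. With the exponents $(1+\delta)\gamma_j$ it gives uniform integrability. Hence $\av{\Phi_{\eps,L}}/\av{\Phi_L}\to1$ as $\eps\to0$, uniformly in $L$.

Finally, $\log D(\la_j)=M(g_{\la_j})$ in the bulk. At an edge, $V'-2m=rb$ gives
\[
\log D(\la_j)=M(g_{\la_j})-\tfrac23(y_j)_+^{3/2}+o(1).
\]
As $\eps\to0$, the extra term cancels the first term of $e_a$.

Let $\mathcal R_N$ be the left side of (\ref{main}) divided by its right side with the $F_a$ omitted. Let $F_a(L)$ be the expression under the limit in (\ref{S}) or (\ref{A}). Combining (\ref{screen}), (\ref{local}) and the Gaussian factor, we find
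\[
\limsup_{N\to\infty}\Big|\log\mathcal R_N-\sum_a\log F_a(L)\Big|\le\delta(\eps)+C_\eps L^{-1/2},\qquad\lim_{\eps\to0}\delta(\eps)=0 .
\]
The quantity $\mathcal R_N$ depends on neither $L$ nor $\eps$. Applied to a single window, this inequality shows that $\log F_a(L)$ is Cauchy as $L\to\infty$. So the limits (\ref{S}) and (\ref{A}) exist and are positive and finite. Applied to all the windows, it gives $\mathcal R_N\to\prod_aF_a$. This proves the Theorem. \qed

\end{document}
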